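\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\usepackage[round]{natbib}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator*{\argmin}{arg\,min}
\DeclareMathOperator*{\argmax}{arg\,max}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Best Responses Suffice for Saddle Point Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every bounded convex-concave saddle point (SP) problem in dimension $d$ can be solved to relative accuracy $\epsilon$ with a number of best-response queries polynomial in $d$ and $\log(1/\epsilon)$. The algorithm never sees a value or a gradient of the objective. It needs no smoothness, strong convexity, bilinearity or weak coupling. Fictitious play uses the same information, and its rate can be slower than any prescribed power of the number $t$ of steps. Our method is randomized and affine invariant. It runs a form of fictitious play on the vertices of a simplex, with weights that make the volume grow geometrically while a smoothed error stays bounded. As a consequence, Frank-Wolfe corners are enough to solve every smooth SP problem at the rate $1/t$, up to factors polynomial in $d$ and $\log t$.
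\end{abstract}

\section{Introduction}

Fictitious play (FP) \citep{brown} solves a zero-sum game by averaging best responses. The Frank-Wolfe (FW) algorithm \citep{frank}, run with a preset step size, minimizes a convex function by averaging the answers of a linear minimization oracle (LMO). Neither update rule ever reads a payoff. \citet{gidel} analyzed SP-FW, the saddle point version of FW, which reduces to FP on matrix games. They proved geometric rates for strongly convex-concave objectives with a weak coupling between the players, and for strongly convex sets with non-vanishing gradients. Without such assumptions the method can be extremely slow. Does the fault lie with the update rule, or with the information that it uses?

We show that the information is sufficient. We solve
\begin{equation}\label{eq:sp}
\min_{x\in\X}\max_{y\in\Y}\L(x,y),\quad\text{with only access to }\ 
\mathrm{BR}(x,y)\in\argmin_{x'\in\X}\L(x',y)\times\argmax_{y'\in\Y}\L(x,y'),
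\end{equation}
where $\X$ and $\Y$ are compact convex sets and $\L$ is an unknown bounded function, convex in $x$ and concave in $y$. The oracle returns a pair of strategies and nothing else.

\paragraph{Examples of best-response oracles.}
In robust learning, the two halves of the oracle are a training routine and an adversary, both used as black boxes. For a convex program $\min\{f_0(x):f_j(x)\le0\}$, take the Lagrangian with multipliers in $\{y\ge0:\sum_jy_j\le y_{\max}\}$. One half of the oracle minimizes the Lagrangian at given prices. The other names a most violated constraint, if there is one, without saying by how much it is violated. In economic applications, the choices of the players are often observable while their utilities are not.

\paragraph{Related work.}
\citet{robinson} proved that FP converges on $p\times q$ matrix games, and \citet{shapiro} extracted the rate $O(t^{-1/(p+q-2)})$. The rate $O(t^{-1/2})$ conjectured by \citet{karlin} was refuted by \citet{daskalakis} for adversarial ties and by \citet{wang} without ties. \citet{abernethy} then built, for every $k\ge2$, a game with rate $\Theta(t^{-1/k})$. For nonlinear problems, \citet{hough} proved the convergence of FW conjectured by \citet{hammond}. \citet{harks} obtained an $O(1/t)$ rate on polytopes under a coercivity condition, with instance-dependent constants. \citet{hofbauer} treated~\eqref{eq:sp} in general. They showed that the error decays exponentially along the \emph{continuous-time} best-response dynamics, as \citet{harris} had done for matrix games. This does not bound the number of queries, since the vector field is discontinuous.

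Few other methods stay within the model~\eqref{eq:sp}. On matrix games, responding to a random subsample of the history gives bounds polynomial in $1/\epsilon$ \citep{li}. \citet{goldberg} introduced best-response query complexity for bimatrix games. They reached a polylogarithmic dependence on $1/\epsilon$ when one player has a constant number of pure strategies, by learning the finitely many best-response regions. Problem~\eqref{eq:sp} is also a fixed point problem for a black-box map. For general maps, such problems need a number of queries exponential in the dimension \citep{hirsch,babichenko}. The remaining approaches use more information: subgradients for cutting planes \citep{nemirovski}, a representation of the operator \citep{juditsky}, or payoff values \citep{hazan}.

Our proof borrows its Lyapunov function from \citet{harris} and \citet{hofbauer}, and it uses random smoothing in the tradition of \citet{hannan} and \citet{duchi}. The volume of a simplex serves as a measure of progress in \citet{lenstra} and \citet{yamnitsky}. Our weights solve an equation of the kind met in trust-region methods \citep{more}.

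\paragraph{Contributions.}
In \S~\ref{sec:alg}, we introduce an algorithm for~\eqref{eq:sp}. In \S~\ref{sec:main}, we prove that it needs $O((d\log(d/\epsilon))^{10})$ queries on every bounded convex-concave function, even if the responses are slightly inexact. To our knowledge, no bound polynomial in $d$ and $\log(1/\epsilon)$ was known for general convex-concave functions in this model. In \S~\ref{sec:corner}, we return to the oracle of SP-FW and obtain a nearly $1/t$ rate for all smooth objectives over all compact convex sets.

\section{Saddle point inflating simplex (SP-IS)}\label{sec:alg}

\paragraph{The suboptimality error and the oracle.}
Let $\Z:=\X\times\Y\subset\R^d$. Working in the affine hull if necessary, we assume that $\Z$ has a nonempty interior. Let $G>0$ satisfy $\sup\L-\inf\L\le G$. For $z=(x,y)$ and $z'=(x',y')$, set
\begin{equation}\label{eq:h}
\Psi(z,z'):=\L(x,y')-\L(x',y),\qquad h(z):=\sup_{z'\in\Z}\Psi(z,z').
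\end{equation}
The primal-dual error $h$ takes values in $[0,G]$ and vanishes exactly at the saddle points. A \emph{$\delta$-best response} at $z$ is a point $\hat z\in\Z$ with $\Psi(z,\hat z)\ge h(z)-\delta$. The oracle of~\eqref{eq:sp} is the case $\delta=0$. Among the valid answers, the oracle may choose adversarially, knowing all that the algorithm has done so far.

\paragraph{Difficulty: a response is not a cutting plane.}
Suppose that the query $(x,y)$ receives the answer $(\hat x,\hat y)$. Take any $(x^*,y^*)\in\Z$ such that $u:=x-x^*$ and $\hat u:=\hat x-x^*$ are linearly independent, and likewise $v:=y-y^*$ and $\hat v:=\hat y-y^*$. Choose positive definite matrices $P,P'$ with $u^\top P\hat u=v^\top P'\hat v=0$, and put $M:=u\hat v^\top P'/\|u\|^2-P\hat uv^\top/\|v\|^2$. Then $Mv=-P\hat u$ and $M^\top u=P'\hat v$. Hence
\[
(x',y')\mapsto\tfrac12\|x'-x^*\|_P^2+(x'-x^*)^\top M(y'-y^*)-\tfrac12\|y'-y^*\|_{P'}^2
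\]
produces this answer and has its saddle point at $(x^*,y^*)$. When both blocks have dimension at least two, a typical answer therefore excludes only a null set of candidates. Instead of shrinking a set that contains the solution, we will grow a set on which the error is small.

\paragraph{Fictitious play on a cone.}
Let $\K:=\{(\sigma z,\sigma):\sigma\ge0,\ z\in\Z\}\subset\R^{d+1}$. For $u=(\sigma z,\sigma)\in\K$, define the \emph{mass} $\tau(u):=\sigma$, the \emph{lifted error} $V(u):=\sigma h(z)$ and, if $\sigma>0$, the strategy pair $\pi(u):=z$. In these coordinates FP reads $u\leftarrow u+(\mathrm{BR}(\pi(u)),1)$. Its mass grows linearly, and each step can increase $V$. We want the mass to grow exponentially while $V$ stays bounded. The following lemma is our only source of information about $\L$.

\begin{lemma}[Pooled responses]\label{lem:pool}
Let $(u_r)$ be finitely many interior points of $\K$, let $\hat z_r$ be a $\delta$-best response at $\pi(u_r)$, and set $a_r:=(\hat z_r,1)$. There are linear functions $\ell_r$ on $\R^{d+1}$ such that
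\begin{equation}\label{eq:minorant}
\ell_r\le V\text{ on }\K,\qquad \ell_r(u_r)\ge V(u_r)-\delta\,\tau(u_r),
\end{equation}
and, for all weights $c_r\ge0$,
\begin{equation}\label{eq:pool}
\sum_rc_r\,\ell_r(w)\le0,\qquad\text{where }w:=\sum_rc_ra_r.
\end{equation}
\end{lemma}

Roughly, if each $u_r$ moves by a small multiple of $c_rw$, then the total error does not increase to first order. The algorithm cannot observe the $\ell_r$, but it is free to choose the weights. It uses this freedom to spread the points apart.

\paragraph{The algorithm.}
The input consists of $\epsilon\in(0,1]$, points $z_0,\dots,z_d\in\Z$ and a number $\rho\ge1$ with
\begin{equation}\label{eq:rho}
\vol(\Z)\le\rho^d\,\vol(\conv\{z_0,\dots,z_d\}).
\end{equation}
Such points exist with $\rho=2d$ for every $\Z$. They can be found with $2d$ LMO calls that do not involve $\L$ (Lemma~\ref{lem:init}). The parameters are
\begin{equation}\label{eq:param}
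\begin{gathered}
n:=d+2,\qquad R:=7n/\epsilon,\qquad J:=\lceil\log_2(R\rho)\rceil,\qquad m:=nJ,\\
\theta:=1/(4m),\qquad\gamma:=10^{-4}m^{-4},\qquad N:=(400m^2)^2.
\end{gathered}
\end{equation}
The state is a full-dimensional simplex in $\K$, whose $n$ vertices are the columns of a matrix $B$. Its points are $Bp$ for $p$ in the probability simplex $\Delta\subset\R^n$. We write $H:=\{v\in\R^n:\one^\top v=0\}$, and $\|\cdot\|$ is the Euclidean norm. For a \emph{layer} $0\le k\le J$ and a vertex $1\le i\le n$, define the \emph{cell}
\begin{equation}\label{eq:cell}
Q_{k,i}:=\{p\in\R^n:\ \one^\top p=1,\ \ k\theta\le p_j\le(k+1)\theta\ \text{ for all }j\ne i\}.
\end{equation}
In the coordinates $(p_j)_{j\ne i}$, this is a cube of side $\theta$. It lies in $\Delta$, because its points satisfy $p_i\ge1-2nJ\theta=1/2$. Layer $0$ is the outermost one and is used only in the analysis.

\begin{algorithm}[ht]
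\caption{Saddle point inflating simplex: \textbf{SP-IS}$(z_0,\dots,z_d,\rho,\epsilon)$}\label{alg}
\begin{algorithmic}[1]
\STATE Let $B$ have the columns $0,(z_0,1),\dots,(z_d,1)$
\WHILE{$\tau(B\one)<R$}
\STATE Draw $N$ independent uniform points in each cell $Q_{k,i}$ with $k\ge1$. Call all these points $p_r$, and give those of layer $k$ the weight $\lambda_r:=2^{k-J}/N$
\STATE Query a response $\hat z_r$ at each $\pi(Bp_r)$, and set $a_r:=(\hat z_r,1)$
\STATE Let $\Omega\in\R^{n\times n}$ solve $\one^\top\Omega=0$ and $B\Omega=\sum_r\lambda_ra_rp_r^\top$ \label{l:Omega}
\STATE Find $\kappa>0$ and $\omega\in H$ with $\|\omega\|=1$ and $\Omega(\one+\omega)=\kappa\omega$ \label{l:omega}
\STATE Update $B:=B+\gamma\,(B\omega)(\one+\omega)^\top$ \label{l:update}
\ENDWHILE
\RETURN $\bar z:=\pi(B\one)$
\end{algorithmic}
\end{algorithm}

Line~\ref{l:omega} always has a solution, given by a real root of a polynomial of degree at most $2(d+1)$ (Lemma~\ref{lem:step}). Apart from this root and the sampling, an iteration takes polynomially many arithmetic operations. As in FW, every query is a convex combination of the initial points and of past responses. The method is affine invariant, and its step size involves no constant of $\L$.

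\section{SP-IS for general convex-concave functions}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $\L$ be convex-concave on $\Z$ with $\sup\L-\inf\L\le G$, and assume~\eqref{eq:rho}. Suppose that every answer of the oracle is a $\delta$-best response, where $0\le\delta\le10^{-6}m^{-9}\epsilon G$. Then SP-IS stops after at most $T:=10^4m^5$ iterations, and its output satisfies
\[
\E\,h(\bar z)\le\epsilon G.
\]
The total number of queries is at most
\[
TmN=O(m^{10})=O\Big(\big(d\log(d\rho/\epsilon)\big)^{10}\Big).
\]
\end{theorem}

The algorithm does not need to know $G$. By Markov's inequality, running it with $\epsilon\beta$ in place of $\epsilon$ gives $h(\bar z)\le\epsilon G$ with probability at least $1-\beta$. If $\L$ is $\mu$-strongly convex-concave with saddle point $z^*$, then $\frac\mu2\|\bar z-z^*\|^2\le\Psi(\bar z,z^*)\le h(\bar z)$. The cost of locating $z^*$ thus depends on the strong convexity and on the coupling only through $\log(G/\mu)$.

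The proof uses only that $\Psi$ is bounded, antisymmetric and convex in its first argument. It therefore also covers networks of players in which, along each edge $(i,j)$, player $i$ pays player $j$ a bounded convex-concave amount $\L_{ij}(z_i,z_j)$. Here $\Psi(z,z')=\sum_{(i,j)}[\L_{ij}(z_i,z_j')-\L_{ij}(z_i',z_j)]$, the error $h$ is the sum of the players' regrets, and $G$ is a bound on $|\Psi|$.

\paragraph{Proof sketch.}
Normalize $G=1$ and write $\phi:=\one+\omega\ge0$. The update multiplies $B$ on the right by $I+\gamma\omega\phi^\top$, whose determinant is $1+\gamma$. The volume of the simplex thus grows geometrically. Since the simplex stays in $\K$, its mass must reach $R$ within $T$ iterations.

To control the error, let $\E_{k,i}$ denote the average over $p\in Q_{k,i}$, and define
\begin{equation}\label{eq:Phi}
F_{k,i}(B):=\E_{k,i}V(Bp),\qquad \Phi(B):=1+\sum_{k=1}^J2^{k-J}\sum_{i=1}^nF_{k,i}(B).
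\end{equation}
The point $Bp$ moves by $\gamma\ip\phi pB\omega$. Line~\ref{l:omega} says precisely that $B\omega$ is a positive multiple of the pooled response with weights $c_r=\lambda_r\ip\phi{p_r}$. By Lemma~\ref{lem:pool}, the sampled first-order change of $\Phi$ is therefore nonpositive.

The main difficulty is to make the sampling error and the second-order term small \emph{relative to $\Phi$}. The function $V$ may be of order $1$ on a cell and of order $1/\epsilon$ just next to it. With a single smoothing distribution, such a steep region could dominate the average and still be missed by every sample. The layers prevent this. A neighborhood of layer $k$ lies in the convex hull of the centers of layer $k-1$. So the \emph{supremum} of $V$ near layer $k$ is bounded by \emph{averages} on layer $k-1$, whose weight is smaller only by a factor two. The recursion ends at layer $0$, where the trivial bound $V\le\tau$ suffices because $2^{-J}R\le1$.

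It follows that each iteration multiplies $\E\,\Phi$ by at most $1+1/T$. At the end, $\E\,\Phi\le7n$ and $h(\bar z)\le\Phi/R$. The full proof is in Appendices~\ref{app:pool}--\ref{app:conv}.

\section{SP-IS with Frank-Wolfe corners}\label{sec:corner}

\paragraph{The corner oracle.}
When $\L$ is differentiable, SP-FW with a preset step size sees it only through the FW corner
\[
s(z)\in\argmin_{s\in\Z}\big\langle s,\big(\nabla_x\L(z),-\nabla_y\L(z)\big)\big\rangle .
\]
The lower bounds of \citet{abernethy} show that, with step size $1/(t+1)$, it has no universal polynomial rate. The same oracle nevertheless supports a rate of nearly $1/t$.

\begin{theorem}\label{thm:corner}
Let $\L$ be convex-concave with an $L$-Lipschitz gradient and $\sup\L-\inf\L\le G$. Set $C:=L(D_\X^2+D_\Y^2)/2$, where $D_\X,D_\Y$ are the diameters of the sets. Given $G$, $C$, $\epsilon\in(0,1]$ and a point of $\Z$, one can compute $\bar z$ with $\E\,h(\bar z)\le\epsilon G$ from $2d$ LMO calls that do not involve $\L$ and
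\[
O\Big(m^{10}+m^{19}\,\frac{C}{\epsilon G}\Big)\ \text{ FW corners},\qquad\text{where }m=O\big(d\log(d/\epsilon)\big).
\]
No value or gradient of $\L$ is used.
\end{theorem}

\begin{proof}
Initialize SP-IS by Lemma~\ref{lem:init}. To answer a query $(x,y)$, run FW on $\L(\cdot,y)$ and on $-\L(x,\cdot)$ with step sizes $2/(j+2)$. A step of the first run at $x'$ needs only the first block of $s(x',y)$, and similarly for the second run. After $j\ge1$ steps, FW on a convex function with an $L$-Lipschitz gradient over a set of diameter $D$ has error at most $2LD^2/(j+2)$ \citep[Theorem~1 and Lemma~7]{jaggi}. Thus $2j$ corners give a $4C/(j+2)$-best response. Take $j=\max\{1,\lceil4\cdot10^6m^9C/(\epsilon G)\rceil\}$ and apply Theorem~\ref{thm:main}.
\end{proof}

\paragraph{Conclusion.}
Best responses carry enough information to solve any bounded convex-concave problem with polynomially many queries in $d$ and $\log(1/\epsilon)$. The slow rates of FP are therefore due to its update rule. Our results concern oracle complexity with real arithmetic. The exponents are large and unoptimized, and SP-IS is not meant to compete with methods that can read gradients. We do not know the optimal exponents, whether Theorem~\ref{thm:main} has a deterministic counterpart, or whether Theorem~\ref{thm:corner} extends to all Lipschitz monotone variational inequalities.

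\appendix
\section*{Appendix}

\paragraph{Outline.}
Appendix~\ref{app:pool} proves Lemma~\ref{lem:pool}. Appendix~\ref{app:step} shows that SP-IS is well defined and bounds its number of iterations. Appendix~\ref{app:layers} contains the estimates on the layers, and Appendix~\ref{app:conv} completes the proof of Theorem~\ref{thm:main}. Appendix~\ref{app:init} constructs the initial simplex. Dividing $\L$ and $\delta$ by $G$ does not affect the algorithm, so we assume $G=1$ throughout.

\section{The lifted error}\label{app:pool}

The function $\Psi$ is convex in its first argument, and $\Psi(z,z')=-\Psi(z',z)$. So $h$ is convex, and $h(z)\ge\Psi(z,z)=0$. Consequently $V$ is positively homogeneous and convex, hence subadditive, and
\begin{equation}\label{eq:trivial}
0\le V\le\tau\quad\text{on }\K.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:pool}]
The point $\pi(u_r)$ is interior to $\Z$, so the convex function $\Psi(\cdot,\hat z_r)$ has a subgradient there. This gives an affine minorant on $\Z$ that is exact at $\pi(u_r)$. Write it as $z\mapsto\ell_r(z,1)$, with $\ell_r$ linear. Then $\ell_r(z,1)\le\Psi(z,\hat z_r)\le h(z)$ on $\Z$, and
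\[
\ell_r(\pi(u_r),1)=\Psi(\pi(u_r),\hat z_r)\ge h(\pi(u_r))-\delta.
\]
Homogeneity gives~\eqref{eq:minorant}. By antisymmetry,
\[
\sum_rc_r\ell_r(w)=\sum_{r,r'}c_rc_{r'}\,\ell_r(\hat z_{r'},1)\le\sum_{r,r'}c_rc_{r'}\,\Psi(\hat z_{r'},\hat z_r)=0.\qedhere
\]
\end{proof}

\section{Growth of the simplex}\label{app:step}

Call $B$ \emph{admissible} if its columns are affinely independent points of $\K$, and write $\vol(B)$ for the volume of their convex hull. The initial matrix is admissible by~\eqref{eq:rho}. We denote the updated matrix by $B^+$.

\begin{lemma}[One iteration]\label{lem:step}
Let $B$ be admissible. Then each $Bp_r$ is interior to $\K$, and Lines~\ref{l:Omega} and~\ref{l:omega} have solutions. With $\phi:=\one+\omega$ and $c_r:=\lambda_r\ip\phi{p_r}$, we have $\phi\in[0,2]^n$, $0\le c_r\le2\lambda_r$ and
\begin{equation}\label{eq:consistent}
B\omega=\kappa^{-1}\sum_rc_ra_r.
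\end{equation}
Moreover, $B^+$ is admissible and $\vol(B^+)=(1+\gamma)\vol(B)$.
\end{lemma}

\begin{proof}
The entries of $p_r$ are positive, so $Bp_r$ is interior to a full-dimensional simplex contained in $\K$. By affine independence, the square matrix $\binom{B}{\one^\top}$ is invertible. Hence Line~\ref{l:Omega} has a unique solution $\Omega$, whose range lies in $H$.

Let $\Omega_H:H\to H$ be the restriction of $\Omega$. By Cramer's rule,
\[
(\kappa I-\Omega_H)^{-1}\Omega\one=P(\kappa)/q(\kappa),
\]
where $P$ is an $H$-valued polynomial, $q$ is a scalar polynomial, and $\deg P<\deg q\le n-1$. After cancelling common factors, $P$ and $q$ never vanish simultaneously. The polynomial identity
\begin{equation}\label{eq:identity}
\Omega\big(q(\kappa)\one+P(\kappa)\big)=\kappa P(\kappa)
\end{equation}
holds for all $\kappa$. At any positive root $\kappa$ of $\|P\|^2-q^2$, we have $q(\kappa)\neq0$, and $\omega:=P(\kappa)/q(\kappa)$ solves Line~\ref{l:omega}.

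Suppose that there is no positive root. The polynomial $\|P\|^2-q^2$ is negative for large $\kappa$, so $\|P\|<|q|$ on $(0,\infty)$. Let $\omega_0\in H$ be a limit point of $P(\kappa)/q(\kappa)$ as $\kappa\downarrow0$. Then $\|\omega_0\|\le1$, and~\eqref{eq:identity} gives $\Omega(\one+\omega_0)=0$. But $\one+\omega_0$ is nonnegative and its entries sum to $n$. Since $\tau(a_r)=1$, we get
\[
\tau\big(B\Omega(\one+\omega_0)\big)=\sum_r\lambda_r\ip{\one+\omega_0}{p_r}>0,
\]
a contradiction. So Line~\ref{l:omega} has a solution.

The bounds on $\phi$ and $c_r$ follow from $\|\omega\|=1$. Applying $B$ to $\Omega\phi=\kappa\omega$ gives~\eqref{eq:consistent}. In particular $B\omega\in\K$. Column $i$ of $B$ is increased by $\gamma\phi_iB\omega$, so it stays in $\K$. Finally, as $\one^\top\omega=0$,
\[
\binom{B^+}{\one^\top}=\binom{B}{\one^\top}(I+\gamma\omega\phi^\top),\qquad
\det(I+\gamma\omega\phi^\top)=1+\gamma\ip\phi\omega=1+\gamma.
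\]
The volume is proportional to $|\det\binom{B}{\one^\top}|$, which concludes the proof.
\end{proof}

\begin{lemma}[Termination]\label{lem:stop}
SP-IS performs at most $T=m/\gamma=10^4m^5$ iterations.
\end{lemma}

\begin{proof}
The initial volume is $v_0=\vol(\conv\{z_0,\dots,z_d\})/(d+1)$. As long as $\tau(B\one)<R$, the simplex lies in $\{u\in\K:\tau(u)\le R\}$. This set has volume $R^{d+1}\vol(\Z)/(d+1)\le(R\rho)^{d+1}v_0$. After $T$ iterations, the volume of the simplex is
\[
(1+\gamma)^Tv_0\ge2^{\gamma T}v_0=2^{nJ}v_0\ge(R\rho)^{d+2}v_0>(R\rho)^{d+1}v_0.
\]
So $\tau(B\one)\ge R$ by then.
\end{proof}

\section{Estimates on the layers}\label{app:layers}

Fix an admissible $B$ and set $f(p):=V(Bp)$, a bounded nonnegative convex function on $\Delta$. At almost every $p$, it has a gradient along $H$, which we denote by $\nabla f(p)\in H$. The center of $Q_{k,i}$ is
\[
o_{k,i}:=(k+\tfrac12)\theta\,\one+\big(1-n(k+\tfrac12)\theta\big)e_i.
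\]
By summation and by Jensen's inequality,
\begin{equation}\label{eq:centers}
\sum_io_{k,i}=\one,\qquad f(o_{k,i})\le F_{k,i}.
\end{equation}
For $1\le k\le J$, define
\[
U_{k,i}:=F_{k-1,i}+3\theta\sum_jF_{k-1,j}.
\]
We also use the second difference $D_\sigma(p;v):=f(p+\sigma v)+f(p-\sigma v)-2f(p)$.

\begin{lemma}[Each layer controls the next]\label{lem:layers}
Suppose that $\tau(B\one)\le R$. Then
\begin{equation}\label{eq:sumU}
\sum_{k=1}^J\sum_{i=1}^n2^{k-J}U_{k,i}\le4\Phi(B).
\end{equation}
Moreover, for all $k\ge1$, all $i$ and all unit vectors $v\in H$:
\begin{enumerate}
\item[(a)] if $p\in Q_{k,i}$ and $|\sigma|\le\theta/2$, then $p+\sigma v\in\Delta$ and $0\le f(p+\sigma v)\le U_{k,i}$;
\item[(b)] $\|\nabla f(p)\|\le2U_{k,i}/\theta$ for almost every $p\in Q_{k,i}$;
\item[(c)] if $0<\sigma\le\theta/4$, then $\E_{k,i}D_\sigma(p;v)\le8\sqrt n\,U_{k,i}\,\sigma^2/\theta^2$.
\end{enumerate}
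\end{lemma}

\begin{proof}
Since $3n\theta\le1$, we have $\sum_iU_{k,i}\le2\sum_iF_{k-1,i}$. The left side of~\eqref{eq:sumU} is thus at most $4\sum_{k=0}^{J-1}2^{k-J}\sum_iF_{k,i}$. In this sum, the terms with $k\ge1$ add up to at most $\Phi(B)-1$. By~\eqref{eq:trivial}, \eqref{eq:centers} and the linearity of $\tau$, the term with $k=0$ satisfies
\[
2^{-J}\sum_iF_{0,i}\le2^{-J}\sum_i\tau(Bo_{0,i})=2^{-J}\tau(B\one)\le1.
\]
This proves~\eqref{eq:sumU}. Now write $Q:=Q_{k,i}$ and $U:=U_{k,i}$.

(a) Let $p':=p+\sigma v$ and $b:=(k-\frac12)\theta\le1/(4n)$. Then $b\le p'_j\le b+2\theta$ for $j\ne i$, and $p'_i\ge\frac12-\frac\theta2\ge b$. The numbers $\alpha_j:=(p'_j-b)/(1-nb)$ are nonnegative and sum to one, and $p'=\sum_j\alpha_j\,o_{k-1,j}$. As $1-nb\ge3/4$, we have $\alpha_j\le3\theta$ for $j\ne i$. Convexity and~\eqref{eq:centers} give $f(p')\le\sum_j\alpha_jF_{k-1,j}\le U$.

(b) For every unit $v\in H$, convexity and (a) give $\frac\theta2\ip{\nabla f(p)}v\le f(p+\frac\theta2v)-f(p)\le U$.

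(c) For $p\in Q$, the convex function $\sigma'\mapsto f(p+\sigma'v)$ takes values in $[0,U]$ on $[-\theta/2,\theta/2]$. It is therefore $4U/\theta$-Lipschitz on $[-\theta/4,\theta/4]$. So $\chi(p):=f(p+\sigma v)-f(p)$ satisfies $|\chi|\le4U\sigma/\theta$ on $Q\cup(Q-\sigma v)$. Since $D_\sigma(p;v)=\chi(p)-\chi(p-\sigma v)$, the quantity to bound is the average of $\chi$ on $Q$ minus its average on $Q-\sigma v$. The part of either cube that the other does not cover has relative volume at most $\sum_{j\ne i}\sigma|v_j|/\theta\le\sigma\sqrt n/\theta$. The two averages thus differ by at most $2\cdot(4U\sigma/\theta)\cdot(\sigma\sqrt n/\theta)$.
\end{proof}

\section{Convergence analysis}\label{app:conv}

\subsection{The potential in one iteration}

\begin{lemma}\label{lem:drift}
Let $B$ be admissible with $\tau(B\one)<R$, and let $\delta\le10^{-6}m^{-9}\epsilon$. Whatever valid answers the oracle gives, the expectation over the samples of one iteration satisfies
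\[
\E\,\Phi(B^+)\le(1+\gamma/m)\,\Phi(B).
\]
\end{lemma}

\begin{proof}
Write $\Phi:=\Phi(B)$, and let $\sum_{k,i}$ range over $1\le k\le J$ and $1\le i\le n$. The vector $\omega$ depends on the samples and on the answers. We therefore bound each error term by a quantity that depends on neither $\omega$ nor the answers.

\emph{Step 1: linearization.}
We have $B^+p=B(p+\sigma\omega)$ with $\sigma:=\gamma\ip\phi p\in[0,2\gamma]$, and $2\gamma\le\theta/4$. By convexity, the remainder $f(p+\sigma\omega)-f(p)-\sigma\ip{\nabla f(p)}\omega$ is nonnegative for $\sigma$ of either sign, and nondecreasing for $\sigma\ge0$. So it is at most the sum of its values at $\pm2\gamma$, which is $D_{2\gamma}(p;\omega)$. Lemma~\ref{lem:layers}(c) holds for every unit vector of $H$. With~\eqref{eq:sumU}, it gives
\begin{equation}\label{eq:lin}
\Phi(B^+)\le\Phi+\gamma\,\omega^\top\Gamma\phi+\frac{128\sqrt n\,\gamma^2}{\theta^2}\,\Phi,
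\qquad\text{where }\Gamma:=\sum_{k,i}2^{k-J}\,\E_{k,i}\big[\nabla f(p)\,p^\top\big].
\end{equation}

\emph{Step 2: sampling.}
Almost surely, $f$ is differentiable at every $p_r$. Let $\widehat\Gamma:=\sum_r\lambda_r\nabla f(p_r)\,p_r^\top$. As $\|\omega\|=1$ and $\phi\in[0,2]^n$,
\[
\omega^\top(\Gamma-\widehat\Gamma)\phi\le S_1:=2\sum_{j=1}^n\|(\Gamma-\widehat\Gamma)e_j\|.
\]
Fix a cell $Q_{k,i}$, and let $\bar p_j$ be the maximum of the $j$th coordinate on it. Then $\sum_j\bar p_j=1+(n-1)\theta\le2$. By Lemma~\ref{lem:layers}(b), the vector $\ip{e_j}p\nabla f(p)$ has norm at most $2U_{k,i}\bar p_j/\theta$ on this cell. By the variance bound, the expected distance between its mean and the average of $N$ independent copies is at most $2U_{k,i}\bar p_j/(\theta\sqrt N)$. Summing over $j$ and over the cells, and using~\eqref{eq:sumU},
\begin{equation}\label{eq:S1}
\E\,S_1\le\frac{8}{\theta\sqrt N}\sum_{k,i}2^{k-J}U_{k,i}\le\frac{32}{\theta\sqrt N}\,\Phi.
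\end{equation}

\emph{Step 3: the responses.}
Apply Lemma~\ref{lem:pool} to the points $u_r=Bp_r$. Let $g_r\in H$ be the vector with $\ip{g_r}v=\ell_r(Bv)$ for all $v\in H$. By~\eqref{eq:consistent} and~\eqref{eq:pool},
\[
\sum_rc_r\ip{g_r}\omega=\kappa^{-1}\sum_rc_r\,\ell_r\Big(\sum_{r'}c_{r'}a_{r'}\Big)\le0.
\]
Since $\omega^\top\widehat\Gamma\phi=\sum_rc_r\ip{\nabla f(p_r)}\omega$ and $0\le c_r\le2\lambda_r$, we obtain
\begin{equation}\label{eq:resp}
\omega^\top\widehat\Gamma\phi\le2\sum_r\lambda_r\|\nabla f(p_r)-g_r\|.
\end{equation}

To bound the right side, set $\sigma:=\gamma/n\le\theta/4$ and take a unit vector $v\in H$. From~\eqref{eq:minorant} and $\tau(Bp_r)\le R$, and then from convexity,
\[
\sigma\ip{g_r}v\le f(p_r+\sigma v)-f(p_r)+\delta R,\qquad
-\sigma\ip{\nabla f(p_r)}v\le f(p_r-\sigma v)-f(p_r).
\]
Adding these, and doing the same for $-v$, gives $\sigma|\ip{g_r-\nabla f(p_r)}v|\le D_\sigma(p_r;v)+\delta R$. Let $v_1,\dots,v_{n-1}$ be a fixed orthonormal basis of $H$. The right side of~\eqref{eq:resp} is then at most
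\[
S_2:=\frac2\sigma\sum_{l=1}^{n-1}\sum_r\lambda_r\big(D_\sigma(p_r;v_l)+\delta R\big).
\]
Lemma~\ref{lem:layers}(c), \eqref{eq:sumU} and $\sum_r\lambda_r\le2n$ yield
\begin{equation}\label{eq:S2}
\E\,S_2\le\frac{2n}\sigma\Big(\frac{32\sqrt n\,\sigma^2}{\theta^2}\,\Phi+2n\delta R\Big)
=\frac{64\sqrt n\,\gamma}{\theta^2}\,\Phi+\frac{4n^3\delta R}\gamma.
\end{equation}

\emph{Step 4: the constants.}
Steps 2 and 3 show that $\omega^\top\Gamma\phi\le S_1+S_2$. Combining~\eqref{eq:lin}, \eqref{eq:S1} and~\eqref{eq:S2} with $\Phi\ge1$,
\[
\E\,\Phi(B^+)\le\Phi\left[1+\gamma\Big(\frac{32}{\theta\sqrt N}+\frac{192\sqrt n\,\gamma}{\theta^2}+\frac{4n^3\delta R}\gamma\Big)\right].
\]
By~\eqref{eq:param}, the bound on $\delta$ and $n\le m$, the three inner terms are at most $0.32/m$, $0.31/m$ and $0.28/m$. Their sum is less than $1/m$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Lemma~\ref{lem:stop} bounds the number of iterations by $T$, and each iteration makes $mN$ queries. Let $B^{(t)}$ be the matrix after $t$ iterations, kept constant once the algorithm has stopped. The samples of each iteration are independent of the past. So Lemma~\ref{lem:drift}, with $\gamma/m=1/T$, gives
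\[
\E\,\Phi(B^{(t+1)})\le(1+1/T)\,\E\,\Phi(B^{(t)}).
\]
Every point of the initial simplex has mass at most one, so $\Phi(B^{(0)})\le1+2n$ by~\eqref{eq:trivial}. The final matrix $B:=B^{(T)}$ therefore satisfies $\E\,\Phi(B)\le e(1+2n)\le7n$. By subadditivity and~\eqref{eq:centers},
\[
V(B\one)\le\sum_iV(Bo_{J,i})\le\sum_iF_{J,i}(B)\le\Phi(B).
\]
Since $\tau(B\one)\ge R$, we conclude that
\[
\E\,h(\bar z)=\E\,\frac{V(B\one)}{\tau(B\one)}\le\frac{7n}R=\epsilon.\tag*{\qed}
\]

\section{The initial simplex}\label{app:init}

The following greedy construction is classical \citep{betke}. We include its proof for completeness.

\begin{lemma}\label{lem:init}
Given $z_0\in\Z$, one can find $z_1,\dots,z_d\in\Z$ satisfying~\eqref{eq:rho} with $\rho=2d$, using $2d$ calls to an LMO over $\Z$.
\end{lemma}

\begin{proof}
For $j=1,\dots,d$, choose $\xi_j\ne0$ orthogonal to $z_1-z_0,\dots,z_{j-1}-z_0$. Two LMO calls give a maximizer $z_j$ of $|\ip{\xi_j}{z-z_0}|$ over $\Z$. The maximum $w_j$ is positive because $\Z$ has a nonempty interior. Let $\Xi$ and $A$ have the columns $\xi_j$ and $z_j-z_0$. The matrix $\Xi^\top A$ is triangular with diagonal entries $\pm w_j$, so $|\det\Xi|\,|\det A|=\prod_jw_j$. The set $\Z$ lies in the parallelepiped $\{z:|\ip{\xi_j}{z-z_0}|\le w_j\text{ for all }j\}$, whose volume is
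\[
\frac{2^d\prod_jw_j}{|\det\Xi|}=2^d|\det A|=2^d\,d!\,\vol(\conv\{z_0,\dots,z_d\}).
\]
The claim follows from $2^d\,d!\le(2d)^d$.
\end{proof}

\end{document}
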